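\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\dm}{\,d\mathfrak m}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Global Classical Solutions of the Relativistic Vlasov Maxwell Boltzmann System in One Space Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The relativistic Vlasov Maxwell Boltzmann system describes a plasma whose particles interact through their electromagnetic field and through binary collisions. We study solutions with planar symmetry and three components of momentum. Smooth data of arbitrary size are shown to launch a unique global smooth solution. There may be any number of species, with equal masses and arbitrary charges, and the data need only be bounded at spatial infinity. The cross section belongs to a class of bounded kernels that vanish at least linearly at zero relative momentum. For an uncharged gas this vanishing is not needed, and global existence follows for the relativistic Boltzmann equation with hard balls. The proof extends the light cone flux estimates of the collisionless theory to particle paths.
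\end{abstract}

\section{Introduction}

With planar symmetry the relativistic Vlasov Maxwell Boltzmann system reads
\begin{equation}\label{sys}
\left\{\begin{aligned}
&\partial_t f^\alpha+\hat v_1\partial_x f^\alpha+e^\alpha(E+\hat v\times B)\cdot\nabla_v f^\alpha=Q(f^\alpha,f),\\
&f=\sum_\alpha f^\alpha,\qquad (\rho,j)=\sum_\alpha e^\alpha\int(1,\hat v)f^\alpha\,dv,\\
&\partial_tE=\nabla\times B-j,\qquad \partial_tB=-\nabla\times E,
\end{aligned}\right.
\end{equation}
where $\alpha=1,\dots,N$. The variables are $t\ge0$, $x\in\R$ and $v\in\R^3$, the fields take values in $\R^3$, and $\nabla=(\partial_x,0,0)$. Species $\alpha$ has density $f^\alpha\geq0$ and charge $e^\alpha\in\R$. All masses and the speed of light equal one, so that
$$v_0=\sqrt{1+|v|^2},\qquad \hat v=v/v_0 .$$
We write $v_\perp=(v_2,v_3)$, and likewise for other vectors. The component $B_1$ is taken to be constant. Since $\partial_xE_1-\rho$ does not depend on $t$, Gauss's law, with or without a fixed background, persists if it holds initially. Our aim is to prove that large smooth solutions of (\ref{sys}) do not break down.

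A momentum $v$ is identified with the four-vector $(v_0,v)$ when convenient. Let
$$\ip vu=v_0u_0-v\cdot u,\qquad g=g(v,u)=\sqrt{2\ip vu-2},\qquad s=g^2+4 .$$
The collision operator is $Q=Q^+-Q^-$, where
$$Q^+(G,H)=\iint\frac{g\sqrt s}{v_0u_0}\,\sigma(g,\theta)\,G(v')H(u')\,d\omega\,du,\qquad Q^-(G,H)=G\,\nu[H],$$
$$\nu[H](v)=\int q(v,u)H(u)\,du,\qquad q(v,u)=\frac{g\sqrt s}{v_0u_0}\,\bar\sigma(g),\qquad \bar\sigma(g)=\int\sigma\,d\omega .$$
With $P=v+u$, the outgoing four-momenta and the scattering angle are
$$v'=\tfrac12(P+g\omega),\qquad u'=\tfrac12(P-g\omega),\qquad \cos\theta=-\ip{v-u}{\omega}/g ,$$
and $d\omega$ is the uniform probability measure on the two-sphere $\{\ip\omega P=0,\ \ip\omega\omega=-1\}$. We abbreviate $\nu[f]$ to $\nu$.

The cross section $\sigma\ge0$ is measurable. It is always assumed that, for some $\Lambda\ge1$,
\begin{equation}\label{H1}
\sigma(g,\theta)\le\Lambda,\qquad \sigma(g,\theta)\le\Lambda\,(g/g')^\Lambda\,\bar\sigma(g')\quad\text{for }0<g'\le g .
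\end{equation}
If every $e^\alpha$ is zero we speak of the \emph{uncharged case}. Then (\ref{sys}) reduces to the relativistic Boltzmann equation, and nothing more is assumed. In particular hard balls, $\sigma=1$, are allowed. Otherwise we speak of the \emph{charged case}, and assume also that
\begin{equation}\label{H2}
\sigma(g,\theta)\le\Lambda\,g/\sqrt s .
\end{equation}
Both conditions hold for $(g/\sqrt s)^a s^{-b}\sigma_0(\theta)$ with $a\ge1$, $b\ge0$ and $\sigma_0\geq0$ bounded. Among these is $g/\sqrt s$, which lies in the hard potential class of \cite{St10}. They also hold for $\min(1,g/g_*)$, which is the hard ball cross section above an arbitrarily small threshold $g_*>0$.

Fix $k\ge k_0$, where $k_0\ge8$ depends only on $\Lambda$ and $N$ and is given by Lemma \ref{gain}. Let $\|G\|=\sup_{x,v}v_0^k|G|$. Let $Z$ stand for any of the operators $\partial_x$, $v_0\partial_{v_i}$, let $Z^\gamma$ be a product of $|\gamma|$ of them, and put
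$$\cN_\ell(t)=\sum_\alpha\sum_{|\gamma|\le\ell}\|Z^\gamma f^\alpha(t)\|+\sum_{i\le\ell}\|\partial_x^i(E,B)(t)\|_{L^\infty}.$$
The initial data are assumed to be smooth, with $f^\alpha(0)\ge0$ and $\cN_\ell(0)<\infty$ for every $\ell$. This admits compactly supported data, periodic data, and data joining two different equilibria at $x=\pm\infty$. By a \emph{solution} on $[0,T)$ we mean a smooth solution with $f^\alpha\ge0$ for which every $\cN_\ell$ is locally bounded.

Unless stated otherwise, $T$ is finite and $C$ is a constant that depends only on $T$, $\cN_0(0)$, $k$, $\Lambda$, $N$ and the charges. Write
$$F^\alpha=e^\alpha(E+\hat v\times B),\qquad D^\alpha=\partial_t+\hat v_1\partial_x+F^\alpha\cdot\nabla_v .$$
A characteristic of species $\alpha$ is a solution of $\dot X=\hat V_1$, $\dot V=F^\alpha(t,X,V)$. Finally, let
$$z(v,u)=\frac{\hat u_1-\hat v_1}{1-\hat u_1\hat v_1},\qquad
\psi=\begin{cases}z&\text{in the charged case},\\ \operatorname{sgn}z&\text{in the uncharged case},\end{cases}$$
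and define the nonnegative flux
$$h(t,x,v)=\int f(t,x,u)\,(\hat u_1-\hat v_1)\,\psi(v,u)\,du .$$

\begin{theorem}\label{T1}
Every solution on $[0,T)$ satisfies $|E|+|B|\le C$. Moreover, for each $\varepsilon>0$ there is $\Delta>0$, depending only on $\varepsilon$ and on the quantities that determine $C$, such that
$$\int_{t_0}^{t_1}h(t,X(t),V(t))\,dt\le\varepsilon$$
along every characteristic, whenever $0\le t_0<t_1<T$ and $t_1-t_0\le\Delta$.
\end{theorem}

\noindent The field bound is obtained in Section 2 and the flux bound in Section 3.

\begin{theorem}\label{T2}
Every solution on $[0,T)$ satisfies $f^\alpha(t,x,v)\le Cv_0^{-k}$.
\end{theorem}

\noindent This is proved in Section 5, using an estimate of $Q^+$ from Section 4. No derivative of the data enters the bound. Section 6 then establishes the main result.

\begin{theorem}\label{T3}
In both the charged and the uncharged case, all data as above, whatever their size, launch a solution of (\ref{sys}) on $[0,\infty)$. It is unique among $C^1$ solutions with $\cN_1$ locally bounded.
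\end{theorem}

\noindent Two situations are not covered: unequal masses, and charged particles with $\sigma$ exactly constant near $g=0$. The latter is excluded by (\ref{H2}), which is used only in (\ref{nuh}).

Without collisions, global existence in one space dimension is due to Glassey and Schaeffer \cite{GS}, and the one-species problem in three dimensions is treated in the recent preprint \cite{OA}. A linear Fokker Planck term is added in \cite{PS}. With Boltzmann collisions and a Maxwell field, global classical solutions have been constructed near equilibrium (\cite{Guo}, \cite{St06}, and \cite{GuoSt} for the relativistic system) and near vacuum \cite{CL}. We know of no such result for unrestricted inhomogeneous data, in any dimension. For the relativistic Boltzmann equation without fields there are renormalized solutions \cite{DE}, solutions near equilibrium or vacuum (for example \cite{St10}, \cite{HLPZ}), and upper bounds in the homogeneous case \cite{JSY}.

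For the non-relativistic Boltzmann equation in one dimension, interaction estimates go back to \cite{Tar}, \cite{Bony} and \cite{Cer}. Large strong solutions were found for truncated kernels in \cite{BCP} and \cite{Wyn}, and very recently for hard spheres by Zhu \cite{Zhu}. The last of these is the closest earlier work, and Sections 3 to 5 have the same plan. Collisions are counted with an interaction functional and the entropy dissipation, the loss term absorbs part of the gain term, and the rest of the gain term is bounded by a flux. The argument of \cite{Zhu} relies on straight characteristics and on Newtonian collision geometry, and neither is available here.

Our starting point is the method of Glassey, Pankavich and Schaeffer \cite{GPS} for the collisionless system. They integrate the weight $u_0(1\mp\hat u_1)$ over one side of a light ray. The flux through the ray is then a square, with particle part $\int fu_0(1\mp\hat u_1)^2du$, and they apply cone bounds to characteristics that are nearly light-like. The energy bound on the cone survives collisions and controls the fields. To control the collisions we replace the ray by an arbitrary characteristic, and the weight by $1\mp z$. The flux is again a square. Since $z$ is bounded and globally Lipschitz in both momenta, nothing is needed about the force except that it is bounded. The other new ingredient is Lemma \ref{gain}. It shows that this flux suffices to control $Q^+$ at all momenta, although differences of velocities degenerate near the speed of light.

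\section{Conservation Laws and Entropy}

The measure
$$d\mathfrak m=\frac{g\sqrt s}{v_0u_0}\,\sigma\,d\omega\,du\,dv$$
is invariant under the exchange of $(v,u)$ with $(v',u')$, and under that of $(v,v')$ with $(u,u')$; see \cite{Gl}. Hence
$$\int Q(f^\alpha,f)\,dv=0,\qquad\int v_0\,Q(f,f)\,dv=0 .$$
Also $s\le4v_0u_0$, so $q\le4\Lambda$. For a solution, $f^\alpha$, its first derivatives and $Q^\pm(f^\alpha,f)$ are $O(v_0^{-k})$, locally uniformly in time (see (\ref{bil}), which does not involve the equations). This justifies the integrations by parts below.

Set
$$\cE=\int v_0f\,dv+\tfrac12\big(|E|^2+|B_\perp|^2\big),\qquad \cP=\int v_1f\,dv+E_2B_3-E_3B_2,$$
and $K^\pm=(E_2\pm B_3,\ E_3\mp B_2)$. Then $\partial_t\cE+\partial_x\cP=0$ and
$$\cE\pm\cP=\int(v_0\pm v_1)f\,dv+\tfrac12E_1^2+\tfrac12|K^\pm|^2\ge0 .$$
As in \cite{GS} and \cite{GPS}, integration over a backward light cone gives
\begin{equation}\label{cone}
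\begin{aligned}
\int_0^t(\cE-\cP)(\tau,x-t+\tau)\,d\tau&+\int_0^t(\cE+\cP)(\tau,x+t-\tau)\,d\tau\\
&=\int_{x-t}^{x+t}\cE(0,y)\,dy\le C .
\end{aligned}
\end{equation}
Maxwell's equations and conservation of charge give
\begin{equation}\label{max}
\begin{gathered}
(\partial_t\pm\partial_x)K^\pm=-j_\perp,\\
(\partial_t+\partial_x)\big(E_1-E_1(0,x)\big)=\rho-j_1-\rho(0,x).
\end{gathered}
\end{equation}
Since
\begin{equation}\label{null}
v_0\mp v_1\ge\frac{1+|v_\perp|^2}{2v_0}\ge|\hat v_\perp| ,
\end{equation}
we have $|j_\perp|\le C(\cE\mp\cP)$. Similarly $|\rho-j_1|\le C(\cE-\cP)$. Integrating (\ref{max}) along light rays and using (\ref{cone}), we obtain
\begin{equation}\label{fields}
|E|+|B|\le C .
\end{equation}

Next fix $x_1\in\R$ and let $\chi(x)=\exp\big(-\sqrt{1+(x-x_1)^2}\big)$. No constant will depend on $x_1$. From $|\chi'|\le\chi$ and $|\cP|\le\cE$ it follows that $\int\chi\cE\,dx\le C$. Write $p=f^\alpha(v)f^\beta(u)$ and $p'=f^\alpha(v')f^\beta(u')$, and define
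$$\cH=\sum_\alpha\int\big[f^\alpha\log f^\alpha-f^\alpha+v_0f^\alpha+\exp(-v_0)\big]dv,$$
$$\cD=\frac14\sum_{\alpha,\beta}\int(p'-p)\log\frac{p'}p\dm .$$
The integrand of $\cD$ is read as $0$ if $p=p'$, and as $+\infty$ if exactly one of $p,p'$ vanishes. Both integrands are nonnegative. Let $\cH_1$ be defined as $\cH$ with an extra factor $\hat v_1$, so that $|\cH_1|\le\cH$. The $H$-theorem states that
\begin{equation}\label{Hthm}
\int\chi\cH\,dx\,\Big|_0^t+\int_0^t\!\!\int\chi\cD\,dx\,d\tau\le\int_0^t\!\!\int(\chi'\cH_1+\chi E\cdot j)\,dx\,d\tau .
\end{equation}

Because $f^\alpha$ may vanish, we include the justification. Replace $f^\alpha\log f^\alpha-f^\alpha$ by $\int_0^{f^\alpha}\log(\zeta+\epsilon)\,d\zeta$. The symmetries of $\mathfrak m$ then give (\ref{Hthm}) with equality, with $\log(p'/p)$ replaced by $\log(p'_\epsilon/p_\epsilon)$, where $p_\epsilon=(f^\alpha(v)+\epsilon)(f^\beta(u)+\epsilon)$. Where $(p'-p)\log(p'_\epsilon/p_\epsilon)$ is negative, $|p'-p|=O(\epsilon)$. Its negative part is therefore $O\big(\sqrt\epsilon\,|\log\epsilon|\,(\sqrt p+\sqrt{p'})\big)$. The integral of this tends to zero with $\epsilon$, since $k>6$. Fatou's lemma applies to the positive part. The remaining terms converge by domination, since the regularized entropy is $O(\sqrt{f^\alpha})$ uniformly in $\epsilon$.

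By (\ref{fields}), $|E\cdot j|\le C\cE$. Gronwall's inequality now yields
\begin{equation}\label{ent}
\int\chi\cH(t)\,dx+\int_0^t\!\!\int\chi\cD\,dx\,d\tau\le C .
\end{equation}
For $R\ge10$ and $\zeta\ge0$ we have $\zeta\le R+2(\zeta\log\zeta-\zeta+1)/\log R$. Let $I$ be an interval centered at $x_1$ with $|I|\le10^{-2}$. Take $\zeta=f^\alpha\exp(v_0)$ and $R=|I|^{-1/2}$, multiply by $\exp(-v_0)$, and integrate. By (\ref{ent}),
\begin{equation}\label{mass}
\int_I\int f(t,x,v)\,dv\,dx\le\frac{C_1}{\log(1/|I|)},
\end{equation}
where $C_1$ is a fixed constant with the same dependence as $C$.

\section{Bounds on the Flux Across a Characteristic}

For four-vectors $v,u$, with $v$ timelike, define
$$\Pi(v,u)=u_1v_0-u_0v_1,\qquad A(v,u)=u_0v_0-u_1v_1,$$
$$m_v=\sqrt{v_0^2-v_1^2},\qquad n_v=(v_1,v_0,0,0)/m_v .$$
Then $\ip{n_v}{n_v}=-1$, $\ip{n_v}v=0$ and $\Pi(v,u)=-m_v\ip{n_v}u$. For two momenta we have $z=\Pi/A$ and $A^2-\Pi^2=m_v^2m_u^2$. Hence $A\ge m_vm_u\ge1+|v_\perp||u_\perp|$, and so
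\begin{equation}\label{sA}
g^2\le s\le4A .
\end{equation}
For $0<\delta\le1$ call a pair of momenta \emph{transversal} if it belongs to
$$\cT_\delta=\{(v,u):\ \Pi^2\ge\delta g^2A\},$$
and let
$$\nu_\delta[H](v)=\int_{\{u:\,(v,u)\in\cT_\delta\}}q(v,u)H(u)\,du,\qquad\nu_\delta=\nu_\delta[f].$$
We claim that
\begin{equation}\label{nuh}
\nu_\delta\le2\Lambda\delta^{-1}h .
\end{equation}
In the charged case $v_0u_0(\hat u_1-\hat v_1)\psi=\Pi^2/A$, and on $\cT_\delta$ condition (\ref{H2}) gives $v_0u_0q\le\Lambda g^2\le\Lambda\delta^{-1}\Pi^2/A$. In the uncharged case $v_0u_0(\hat u_1-\hat v_1)\psi=|\Pi|$, and on $\cT_\delta$ inequality (\ref{sA}) gives $v_0u_0q\le\Lambda g\sqrt s\le2\Lambda\delta^{-1/2}|\Pi|$. This proves (\ref{nuh}).

The next lemma rests on the fact that many collisions produce transversal pairs. The formula for $\Pi(v',u')$ used in its proof also appears in \cite{HLPZ}.

\begin{lemma}\label{count}
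For every $R\ge2$, and at every $(t,x)$,
$$\int f\nu\,dv\le CR\int fh\,dv+\frac{16\,\cD}{\log R}.$$
\end{lemma}

\begin{proof}
Since $\Pi$ is bilinear and antisymmetric,
$$\Pi(v',u')=-\tfrac12g\,\Pi(P,\omega)=\tfrac12g\,m_P\ip{n_P}\omega .$$
Also $m_P^2=m_{v'}^2+m_{u'}^2+2A(v',u')$ and $g(v',u')=g$. Therefore
$$\Pi(v',u')^2\ge\tfrac12\ip{n_P}\omega^2\,g^2A(v',u').$$
Thus $(v',u')\in\cT_{\delta_0}$, with $\delta_0=1/(8\Lambda^2)$, unless $|\ip{n_P}\omega|<1/(2\Lambda)$. Now $\ip{n_P}\omega$ is uniformly distributed on $[-1,1]$, and $\sigma\le\Lambda\bar\sigma$ by (\ref{H1}). So the exceptional $\omega$ contribute at most half of $\bar\sigma$, and
$$\int f\nu\,dv\le2\sum_{\alpha,\beta}\int_{\{(v',u')\in\cT_{\delta_0}\}}p\dm .$$
By considering $p\le Rp'$ and $p>Rp'$ separately, we see that
$$p\le Rp'+\frac2{\log R}(p'-p)\log\frac{p'}p .$$
In the term containing $Rp'$, exchange primed and unprimed variables. This gives
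$$\int f\nu\,dv\le2R\int f\nu_{\delta_0}\,dv+\frac{16\,\cD}{\log R},$$
and (\ref{nuh}) completes the proof.
\end{proof}

Now take a characteristic $(X,V)$ and times $t_0<t_1<T$ with $t_1-t_0\le\Delta\le1/200$. Put $x_1=X(t_1)$ and
$$I(t)=[x_-(t),x_+(t)],\qquad x_\pm(t)=x_1\pm(t_1-t),\qquad t_0\le t\le t_1 .$$
These are the sections of a backward light cone, so $X(t)\in I(t)$. By (\ref{mass}) the mass in $I(t)$ is at most
$$M=\frac{C_1}{\log(1/(2\Delta))}.$$
Define
$$c(t)=\int_{I(t)}\int f\nu\,dv\,dx=\int_{I(t)}\int Q^+(f,f)\,dv\,dx,\qquad\Gamma=\int_{t_0}^{t_1}c(t)\,dt .$$
Note that $\Gamma$ is finite because $t_1<T$. For $x\in I(t)$ let
$$W(t,x,v)=\int_{x_-}^x\!\int f(t,y,u)(1+\psi)\,du\,dy+\int_x^{x_+}\!\!\int f(t,y,u)(1-\psi)\,du\,dy ,$$
where $\psi=\psi(v,u)$. Since $|\psi|\le1$ we have $0\le W\le2M$.

Differentiate $W$, and substitute for $\partial_tf$ from (\ref{sys}). With $w=1-\operatorname{sgn}(y-x)\psi\in[0,2]$, the result is
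\begin{align*}
(\partial_t+\hat v_1\partial_x)W={}&-2h-\int f(t,x_-,u)(1-\hat u_1)(1+\psi)\,du\\
&-\int f(t,x_+,u)(1+\hat u_1)(1-\psi)\,du\\
&+\int_{I(t)}\int\Big[w\,Q(f,f)+\sum_\beta f^\beta F^\beta\cdot\nabla_uw\Big]du\,dy .
\end{align*}
The two fluxes through the light cone have the favorable sign, and the collision term is at most $2c(t)$. In the uncharged case there is no force term. In the charged case
$$\psi=\tanh\big(\eta(u)-\eta(v)\big),\qquad\eta(v)=\operatorname{arsinh}(v_1/m_v),$$
and $\nabla\eta=(1/v_0,\ -\hat v_1v_\perp/m_v^2)$ has length at most $2$. By (\ref{fields}), both the force term above and $F^\alpha\cdot\nabla_vW$ are then bounded by $CM$. In either case
\begin{equation}\label{DW}
D^\alpha W\le-2h+CM+2c(t).
\end{equation}

We use (\ref{DW}) twice, first to bound $\Gamma$. The flux of $f^\alpha W$ through the sides of the cone is outgoing, so
\begin{align*}
\frac d{dt}\int_{I(t)}\int fW\,dv\,dx&\le\sum_\alpha\int_{I(t)}\int\big[f^\alpha D^\alpha W+WQ(f^\alpha,f)\big]dv\,dx\\
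&\le-2\int_{I(t)}\int fh\,dv\,dx+CM^2+4Mc(t).
\end{align*}
The quantity being differentiated lies between $0$ and $2M^2$. Hence
$$\int_{t_0}^{t_1}\!\!\int_{I(t)}\int fh\,dv\,dx\,dt\le CM^2+2M\Gamma .$$
Combining this with Lemma \ref{count} and (\ref{ent}), we find
$$\Gamma\le CR(M^2+M\Gamma)+\frac C{\log R}.$$
Take $R=M^{-1/2}$. If $\Delta$, and with it $M$, is small enough, the term containing $\Gamma$ on the right may be absorbed, and
$$\Gamma\le\frac{C}{\log(1/M)} .$$
Now integrate (\ref{DW}) along the characteristic. We obtain
$$\int_{t_0}^{t_1}h(t,X(t),V(t))\,dt\le CM+\Gamma\le CM+\frac C{\log(1/M)} .$$
The right side tends to zero with $\Delta$. Together with (\ref{fields}), this proves Theorem \ref{T1}.

\section{Bounds on the Gain Term}

This section concerns functions of momentum alone. Fix $v$, and for a momentum $a$ write $g_a=g(v,a)$ and $s_a=g_a^2+4$. We need an explicit form of the relativistic Carleman representation; other forms may be found in \cite{JSY}.

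\begin{lemma}\label{carl}
For $b\ne v$ let $\xi(\phi)$, $0\le\phi<2\pi$, parametrize by arc length the circle of unit spacelike four-vectors orthogonal to $v$ and $b$. For $r>0$ put
\begin{equation}\label{a}
\lambda=\frac{r^2g_b^2}{s_b},\qquad a=v+\lambda(v+b)+rg_b\sqrt{1+\lambda}\ \xi(\phi).
\end{equation}
Then $a$ is a four-momentum with $g_a=rg_b$ and $g(a,b)^2=(1+r^2)g_b^2$. For measurable $\Phi\ge0$,
$$\iint\frac{g\sqrt s}{v_0u_0}\Phi(v',u')\,d\omega\,du=\frac1\pi\int\frac{g_b\sqrt{s_b}}{v_0b_0}\int_0^\infty\!\!\int_0^{2\pi}(1+\lambda)\,\Phi(a,b)\,r\,d\phi\,dr\,db .$$
\end{lemma}

\begin{proof}
In this proof $\delta$ is the Dirac mass. A computation in the rest frame of $P$ gives
$$\iint\delta^4(a+b-P)\,\Phi(a,b)\,\frac{da}{a_0}\frac{db}{b_0}=\frac{2\pi g}{\sqrt s}\int\Phi(v',u')\,d\omega .$$
Moreover $du/u_0=2\delta(\ip uu-1)\,d^4u$ on $\{u_0>0\}$. For $u=a+b-v$ we have $\ip uv>0$ and
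$$\ip uu-1=2\ip{a-v}{b-v}=g(a,b)^2-g_a^2-g_b^2 .$$
So $v_0$ times the left side of the asserted identity equals
\begin{equation}\label{dirac}
\frac1{2\pi}\iint(s_b+g_a^2)\,\Phi(a,b)\,\delta\big(\ip{a-v}{b-v}\big)\,\frac{da}{a_0}\frac{db}{b_0}.
\end{equation}

For fixed $b$, evaluate the $a$ integral in the rest frame of $v$. There
$$a_0=1+g_a^2/2,\qquad 1+b_0=s_b/2,\qquad|b|=g_b\sqrt{s_b}/2 .$$
Let $a_\parallel$ be the component of $a$ along $b$, and $\phi$ the azimuth. Then $da/a_0=da_0\,da_\parallel\,d\phi$, and the constraint reads $(a_0-1)(b_0-1)=a_\parallel|b|$. With $g_a=rg_b$ this gives
$$a_0-1=\lambda(1+b_0),\qquad a_\parallel=\lambda|b|,\qquad|a|^2-a_\parallel^2=g_a^2(1+\lambda),$$
which is (\ref{a}). The measure becomes $da_0\,d\phi/|b|=2g_bs_b^{-1/2}\,r\,dr\,d\phi$. Since $s_b+g_a^2=s_b(1+\lambda)$, the lemma follows from (\ref{dirac}).
\end{proof}

\begin{lemma}\label{gain}
There is $k_0\ge8$, depending only on $\Lambda$ and $N$, with the following property. For each $k\ge k_0$ there are $\delta\in(0,1)$ and $C$, depending only on $k$, $\Lambda$ and $N$, such that every measurable $G$ with $0\le G\le v_0^{-k}$ satisfies
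$$v_0^k\,Q^+(G,G)\le\frac1{4N}\,\nu[G]+C\,\nu_\delta[G].$$
\end{lemma}

\begin{proof}
Let $C_\Lambda$ denote constants that depend only on $\Lambda$. For a set $\cA$ of pairs $(a,b)$ define
$$J(\cA)=v_0^k\iint q(v,u)\,G(v')G(u')\,\mathbf 1_{\cA}(v',u')\,d\omega\,du .$$
Since $\sigma\le\Lambda\bar\sigma$, it suffices to estimate $J$ on the set of all pairs. Replacing $\omega$ by $-\omega$ shows that $J$ takes the same value on $\cA$ and on its mirror image under $a\leftrightarrow b$. By Lemma \ref{carl}, (\ref{H1}) and $\lambda\le r^2$,
\begin{equation}\label{J}
J(\cA)\le\frac\Lambda\pi\int q(v,b)G(b)\int_0^\infty\!\!\int_0^{2\pi}\mathbf 1_\cA\Big(\frac{v_0}{a_0}\Big)^k(1+r^2)^{1+\Lambda/2}\,r\,d\phi\,dr\,db .
\end{equation}
Let $0<\epsilon<1<L$. Recalling that $r=g_a/g_b$, define
\begin{align*}
\cA_1&=\{b_0\le v_0/k^2\},\\
\cA_2&=\{a_0>v_0/k^2,\ r\le\epsilon\},\\
\cA_3&=\{a_0\ge Lv_0,\ r\le1/\epsilon\},\\
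\cA_4&=\{a_0>v_0/k^2,\ r\le1/\epsilon,\ (v,b)\in\cT_\delta\},\\
\cA_5&=\{v_0/k^2<a_0<Lv_0,\ b_0<Lv_0,\ r\le1,\ (v,a)\notin\cT_\delta,\ (v,b)\notin\cT_\delta\}.
\end{align*}
These five sets and their mirror images cover almost all pairs. Three of them are estimated directly from (\ref{J}):
\begin{equation}\label{J234}
\begin{gathered}
J(\cA_2)\le C_\Lambda k^{2k}\epsilon^2\,\nu[G],\qquad J(\cA_3)\le C_\Lambda L^{-k}\epsilon^{-4-\Lambda}\,\nu[G],\\
J(\cA_4)\le C_\Lambda k^{2k}\epsilon^{-4-\Lambda}\,\nu_\delta[G].
\end{gathered}
\end{equation}

Consider $\cA_1$. The vectors $(v+b)/\sqrt{s_b}$, $(v-b)/g_b$ and $\xi$ are three members of a Lorentz frame, the first being timelike. Their time components therefore satisfy
$$\xi_0^2\le\frac{(v_0+b_0)^2}{s_b}-\frac{(v_0-b_0)^2}{g_b^2}\le\frac{4v_0b_0}{s_b}.$$
It follows from (\ref{a}) that, on $\cA_1$,
$$a_0\ge\Big(\sqrt{(1+\lambda)v_0}-\sqrt{\lambda b_0}\Big)^2\ge(1+\lambda)(1-1/k)^2\,v_0 .$$
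Also $2\ip vb\ge2v_0(b_0-|b|)\ge v_0/b_0\ge k^2$. Thus $g_b^2\ge4$ and $\lambda\ge r^2/2$. Consequently $(v_0/a_0)^k\le16(1+r^2/2)^{-k}$, and for $k\ge8+\Lambda$ we get from (\ref{J})
\begin{equation}\label{J1}
J(\cA_1)\le C_\Lambda\,\nu[G]\int_0^\infty(1+r^2/2)^{1+\Lambda/2-k}\,r\,dr\le\frac{C_\Lambda}k\,\nu[G].
\end{equation}

On $\cA_5$ we show that $\phi$ is confined to a small set. Let $\kappa=\sqrt{2L\delta}$, and take $\delta\le1/16$ so small that $\kappa\le1/2$. Write $\Pi$ and $A$ for their values at $(v,a)$. Since $(v,a)\notin\cT_\delta$, (\ref{sA}) gives $\Pi^2<4\delta A^2$, so $|\Pi|\le A/2$. The identity
$$m_v^2\,a_0=v_0A+v_1\Pi$$
and the bound $a_0<Lv_0$ then imply $A\le2Lm_v^2$. Hence
$$\ip{n_v}a^2=\frac{\Pi^2}{m_v^2}\le\frac{\delta g_a^2A}{m_v^2}\le\kappa^2g_a^2 .$$
In the same way $|\ip{n_v}b|\le\kappa g_b$. Take the product of (\ref{a}) with $n_v$. Using $\ip{n_v}v=0$ and $\lambda\le r^2\le r$, we find
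$$|\ip{n_v}\xi|\le2\kappa .$$
In the rest frame of $v$, $n_v$ is a spatial unit vector. Its component along $b$ is at most $\kappa g_b/|b|\le1/2$ in size. Its projection on the plane of the vectors $\xi$ therefore has length at least $1/2$. Thus $|\cos(\phi-\phi_0)|\le4\kappa$, where $\phi_0$ depends only on $v$ and $b$. The set of such $\phi$ has measure at most an absolute constant times $\kappa$, and (\ref{J}) yields
\begin{equation}\label{J5}
J(\cA_5)\le C_\Lambda k^{2k}\sqrt{L\delta}\ \nu[G].
\end{equation}

Adding (\ref{J234}), (\ref{J1}) and (\ref{J5}), we have
\begin{align*}
v_0^kQ^+(G,G)\le{}&C_\Lambda\Big(\frac1k+k^{2k}\epsilon^2+L^{-k}\epsilon^{-4-\Lambda}+k^{2k}\sqrt{L\delta}\Big)\nu[G]\\
&+C_\Lambda k^{2k}\epsilon^{-4-\Lambda}\,\nu_\delta[G].
\end{align*}
Choose $k_0\geq 8+\Lambda$ with $C_\Lambda/k_0\le1/(16N)$. Given $k\ge k_0$, choose $\epsilon$, then $L$, then $\delta$, so that each of the other three terms in the coefficient of $\nu[G]$ is at most $1/(16N)$.
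\end{proof}

Take $G=v_0^{-k}$ in Lemma \ref{gain} and recall that $q\le4\Lambda$. It follows that, for functions of any sign,
\begin{equation}\label{bil}
\|Q^\pm(G,H)\|\le C\,\|G\|\,\|H\| .
\end{equation}

\section{Bounds on the Particle Densities}

Let $0\le t_0<t_1<T$ with $t_1-t_0\le\Delta$, where $\Delta$ corresponds to $\varepsilon$ as in Theorem \ref{T1}. Define
$$S=\sup_{t_0\le t\le t_1}\max_\alpha\|f^\alpha(t)\| .$$
This is finite, and we may suppose that it is positive. Lemma \ref{gain} applies to $f/(NS)$. With (\ref{nuh}) it gives
$$v_0^k\,Q^+(f^\alpha,f)\le v_0^k\,Q^+(f,f)\le S\big(\tfrac14\nu+Ch\big).$$
Along a characteristic of species $\alpha$ put
$$\Phi(t)=V_0(t)^k\,f^\alpha(t,X(t),V(t)).$$
By (\ref{fields}), $|\dot V_0|\le C$. Hence
$$\dot\Phi+\nu\Phi\le S\big(\tfrac14\nu+Ch+C\big).$$
Since $\nu\ge0$,
$$\int_{t_0}^t\nu(\tau)\exp\Big(-\int_\tau^t\nu\Big)d\tau\le1 .$$
Therefore, by Theorem \ref{T1},
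$$\Phi(t)\le\Phi(t_0)+\tfrac14S+CS(\varepsilon+\Delta),\qquad t_0\le t\le t_1 .$$
Fix $\varepsilon$, and decrease $\Delta$ if necessary, so that $C(\varepsilon+\Delta)\le1/4$. Taking the supremum over $t$, over the species and over the characteristics, we obtain
$$S\le2\max_\alpha\|f^\alpha(t_0)\| .$$
The step $\Delta$ does not depend on $t_0$. So for all $t<T$,
$$\max_\alpha\|f^\alpha(t)\|\le2^{1+T/\Delta}\max_\alpha\|f^\alpha(0)\|,$$
which proves Theorem \ref{T2}.

\section{Global Existence}

Constants in this section may also depend on derivatives of the data.

If $\mathcal L$ is a Lorentz boost, then
$$\big(v_0Q^\pm(G,H)\big)\circ\mathcal L=v_0\,Q^\pm(G\circ\mathcal L,H\circ\mathcal L).$$
The boosts are generated by $Z_i=v_0\partial_{v_i}$, and those near the identity change $v_0$ by a bounded factor. By (\ref{bil}) and dominated convergence we may differentiate with respect to $\mathcal L$. This gives the rule of Cao and Li \cite{CL},
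\begin{equation}\label{leib}
Z_iQ^\pm(G,H)=Q^\pm(Z_iG,H)+Q^\pm(G,Z_iH)-\hat v_i\,Q^\pm(G,H),
\end{equation}
with no regularity required of $\sigma$. The ordinary product rule holds for $\partial_x$.

Polynomials in $\hat v$ and $1/v_0$ are bounded, and each $Z_i$ maps this class of functions to itself. Moreover $\partial_{v_i}=v_0^{-1}Z_i$ and $[Z_i,Z_l]=\hat v_iZ_l-\hat v_lZ_i$. It follows that $[Z^\gamma,D^\alpha]$ is a sum of terms
\begin{equation}\label{comm}
\pi\,Z^{\gamma'}\qquad\text{and}\qquad\pi\,(\partial_x^iU)\,Z^{\gamma'},
\end{equation}
where $\pi$ is such a polynomial, $U$ is a component of $(E,B)$, and
$$1\le|\gamma'|\le|\gamma|,\qquad i+|\gamma'|\le|\gamma|+1 .$$

We first construct a local solution. Let the zeroth iterate be the data. Given the $n$th iterate, solve the linear equations
$$D^{\alpha,n}f^{\alpha,n+1}+\nu[f^n]\,f^{\alpha,n+1}=Q^+(f^{\alpha,n},f^n),$$
where $D^{\alpha,n}$ contains the $n$th fields. Let $(E^{n+1},B^{n+1})$ solve Maxwell's equations with the current of the $n$th iterate. Each iterate takes the given data, is smooth, and has nonnegative densities. Its norms $\cN_\ell$ are locally bounded, because its weighted derivatives solve linear systems with bounded coefficients along characteristics.

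Let $Y_\ell(t)$ be the largest value of $\cN_\ell(t)$ among the iterates up to the $n$th. Apply $Z^\gamma$ to the equation for the densities, multiply by $v_0^k$, and integrate along characteristics, using (\ref{bil}), (\ref{leib}) and (\ref{comm}). For the fields, differentiate $(\partial_t\pm\partial_x)K^\pm=-j_\perp$ and $\partial_tE_1=-j_1$ in $x$ and integrate. For $\ell\ge1$ the result is
$$Y_\ell(t)\le C_\ell\,\cN_\ell(0)+C_\ell\int_0^t\big(1+Y_{\max(1,\ell-1)}\big)\,Y_\ell\,d\tau ,$$
where $C_\ell$ depends only on $\ell$, $k$, $\Lambda$, $N$ and the charges. The case $\ell=1$ bounds $Y_1$, uniformly in $n$, on an interval $[0,t_*]$ whose length depends only on an upper bound for $\cN_1(0)$. For $\ell\ge2$ the inequality is linear in $Y_\ell$. By induction every $Y_\ell$ is bounded on the same interval.

Let $d_n(t)$ be the $\cN_0$ norm of the difference between iterates $n+1$ and $n$. Subtracting the equations, and using (\ref{bil}) and the bound on $\nabla_vf^{\alpha,n}$, we get
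$$d_n(t)\le C\int_0^t(d_n+d_{n-1})\,d\tau .$$
Hence $\sum_nd_n$ converges uniformly on $[0,t_*]$. By the bounds on the derivatives, the limit of the iterates is a solution. The same estimate for the difference of two $C^1$ solutions with bounded $\cN_1$ proves uniqueness.

Let $[0,T)$ be the maximal interval of existence, and suppose that $T<\infty$. By Theorems \ref{T1} and \ref{T2}, $\cN_0\le C$ on $[0,T)$. To bound the derivatives of the fields we use the device of \cite{GS}. Define
$$\varphi^\pm(v)=\frac{v_\perp}{v_0\mp v_1},\qquad J^\pm=\sum_\alpha e^\alpha\int\varphi^\pm f^\alpha\,dv .$$
By (\ref{null}), $|\varphi^\pm|+|\nabla_v\varphi^\pm|\le Cv_0^2$. Since $(1\mp\hat v_1)\varphi^\pm=\hat v_\perp$, equations (\ref{sys}) and (\ref{max}) give
$$(\partial_t\pm\partial_x)\big(\partial_xK^\pm\pm J^\pm\big)=\pm\sum_\alpha e^\alpha\int\big[f^\alpha F^\alpha\cdot\nabla_v\varphi^\pm+\varphi^\pm Q(f^\alpha,f)\big]dv .$$
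The right side and $J^\pm$ are bounded on $[0,T)$, by (\ref{bil}) and $k\ge8$. Hence $\partial_xK^\pm$ is bounded. So is
$$\partial_xE_1=\rho+(\partial_xE_1-\rho)\big|_{t=0}.$$

For $|\gamma|=1$ the coefficients in (\ref{comm}) are now bounded, and (\ref{bil}) and (\ref{leib}) give $\|ZQ(f^\alpha,f)\|\le C\cN_1$. Integrating along characteristics, we obtain
$$\cN_1(t)\le C+C\int_0^t\cN_1\,d\tau .$$
Thus $\cN_1$ is bounded on $[0,T)$. The local construction, started at a time close enough to $T$, continues the solution beyond $T$. This contradicts the choice of $T$, and Theorem \ref{T3} is proved.

\begin{thebibliography}{99}

\bibitem{BCP} A. Biryuk, W. Craig and V. Panferov, Strong solutions of the Boltzmann equation in one spatial dimension, C. R. Math. Acad. Sci. Paris 342 (2006), 843--848.

\bibitem{Bony} J.-M. Bony, Solutions globales born\'ees pour les mod\`eles discrets de l'\'equation de Boltzmann en dimension 1 d'espace, Journ\'ees \'Equations aux d\'eriv\'ees partielles (1987), Exp. XVI.

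\bibitem{CL} C. Cao and X. Li, Global stability of vacuum for the relativistic Vlasov-Maxwell-Boltzmann system, arXiv:2601.04018.

\bibitem{Cer} C. Cercignani, A remarkable estimate for the solutions of the Boltzmann equation, Appl. Math. Lett. 5 (1992), 59--62.

\bibitem{DE} M. Dudy\'nski and M. Ekiel-Je\.zewska, Global existence proof for relativistic Boltzmann equation, J. Stat. Phys. 66 (1992), 991--1001.

\bibitem{Gl} R. Glassey, The Cauchy Problem in Kinetic Theory, SIAM, Philadelphia, 1996.

\bibitem{GPS} R. Glassey, S. Pankavich and J. Schaeffer, Large time behavior of the relativistic Vlasov Maxwell system in low space dimension, Differential Integral Equations 23 (2010), 61--77.

\bibitem{GS} R. Glassey and J. Schaeffer, On the ``one and one-half dimensional'' relativistic Vlasov-Maxwell system, Math. Methods Appl. Sci. 13 (1990), 169--179.

\bibitem{Guo} Y. Guo, The Vlasov-Maxwell-Boltzmann system near Maxwellians, Invent. Math. 153 (2003), 593--630.

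\bibitem{GuoSt} Y. Guo and R. Strain, Momentum regularity and stability of the relativistic Vlasov-Maxwell-Boltzmann system, Comm. Math. Phys. 310 (2012), 649--673.

\bibitem{HLPZ} X. Hu, S. Liu, H. Peng and Y. Zhou, Relativistic collision geometry and global near-vacuum solutions at critical transverse regularity, arXiv:2610.40322.

\bibitem{JSY} J. W. Jang, R. Strain and S.-B. Yun, Propagation of uniform upper bounds for the spatially homogeneous relativistic Boltzmann equation, arXiv:1907.05784.

\bibitem{OA} OpenAI, Global classical solutions of the three-dimensional relativistic Vlasov--Maxwell system, preprint, 2026, github.com/openai/math.

\bibitem{PS} S. Pankavich and J. Schaeffer, Global classical solutions of the ``one and one-half'' dimensional Vlasov-Maxwell-Fokker-Planck system, arXiv:1502.01777.

\bibitem{St06} R. Strain, The Vlasov-Maxwell-Boltzmann system in the whole space, Comm. Math. Phys. 268 (2006), 543--567.

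\bibitem{St10} R. Strain, Asymptotic stability of the relativistic Boltzmann equation for the soft potentials, Comm. Math. Phys. 300 (2010), 529--597.

\bibitem{Tar} L. Tartar, Existence globale pour un syst\`eme hyperbolique semi-lin\'eaire de la th\'eorie cin\'etique des gaz, S\'eminaire Goulaouic-Schwartz (1975--1976), Exp. I.

\bibitem{Wyn} D. Wynter, Global well-posedness and large data estimates for the 1D Boltzmann equation, arXiv:2305.07626.

\bibitem{Zhu} Y. Zhu, Unconditional pointwise bounds for the hard-sphere Boltzmann equation in space dimension one, arXiv:2612.02164.

\end{thebibliography}

\end{document}
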